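\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\tA}{\mathtt{A}}
\newcommand{\tB}{\mathtt{B}}
\newcommand{\tC}{\mathtt{C}}
\newcommand{\tD}{\mathtt{D}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[Topological matings that are not conformal]{Topological matings of quadratic polynomials that are not conformal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct pairs of non-renormalizable quadratic polynomials whose topological mating is a branched covering of the sphere that is not conjugate to any rational map. The ray classes of these pairs are trees of bounded diameter, and no further pinching of the formal mating gives a rational map. Such pairs are dense among the pairs of boundary points of the Mandelbrot set in non-conjugate limbs. So the quadratic mating conjecture fails even for topologically mateable polynomials. The obstruction is analytic: a rational realization would contain an infinite tower of quartic satellite renormalizations, although neither polynomial is renormalizable.
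\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Mating glues two polynomials along their Julia sets in order to produce a rational map. For a given pair, one has to decide
\begin{enumerate}[label=\arabic*)]
\item whether the glued space is a sphere; and
\item whether the induced map of this sphere is conjugate to a rational map.
\end{enumerate}
For post-critically finite quadratic polynomials, both hold exactly when the two parameters are not in conjugate limbs of the Mandelbrot set $\M_2$ \cite{Tan92,Ree92,Shi00}. The \emph{quadratic mating conjecture} predicts the same for all quadratic polynomials with connected and locally connected Julia sets (see \cite{Mil93} and \cite[Conjecture 2.4]{Jun17}).

We show that the second step can fail when the first succeeds:
\begin{itemize}
\item (Theorem \ref{thm:main}: Non-conformal matings.) A dense set of pairs in non-conjugate limbs is topologically mateable and not conformally mateable;
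\item (Theorem \ref{thm:top}: No topological obstruction.) For these pairs the ray classes are trees of bounded diameter;
\item (Theorem \ref{thm:weak}: An analytic obstruction.) No pinching of their formal matings, however coarse, gives a quadratic rational map.
\end{itemize}
Thus the conjecture cannot be rescued by assuming that the topological mating exists, nor by enlarging the ray classes.

These results mark a limit of Sullivan's dictionary.
\begin{itemize}
\item Two distinct ending laminations on a closed surface determine a doubly degenerate Kleinian group. The existence of the group comes from Thurston's double limit theorem, and its action on the sphere is the quotient of the boundary circle by the two laminations \cite{Mj14}. The analogous statement for quadratic dendrites is false.
\item Luo \cite{Luo21} proved a double limit theorem for quasi post-critically finite degenerations. He deduced that two geometrically finite polynomials, one with simplicial Hubbard tree, are mateable if and only if their laminations are non-parallel, that is, contain no closed ray connection. By Theorems \ref{thm:top} and \ref{thm:weak}, this criterion does not extend to geometrically infinite pairs, even in degree two.
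\end{itemize}

\subsection*{Statement of results}
Let $P_\pm(z)=z^2+c_\pm$ have connected and locally connected filled Julia sets $K_\pm$. Add a circle at infinity to each plane, and glue the angle $s$ of $P_+$ to the angle $-s$ of $P_-$. This gives a sphere $S$ with equator $\T=\R/\Z$, and a branched covering $g:S\to S$, the \emph{formal mating}. It acts on $\T$ by $\sigma(s)=2s$.

The \emph{closed ray} $R_s\subseteq S$ consists of the two external rays through $s\in\T$ and their landing points. A \emph{ray class} is a maximal union of closed rays in which any two are joined by a finite chain. It is a graph whose edges are rays and whose vertices lie in $K_\pm$.

The polynomials are \emph{topologically mateable} if collapsing the ray classes gives a sphere. They are \emph{conformally mateable} if the induced map is moreover conjugate to a rational map, conformally on the interiors of $K_\pm$.

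Let $\mathcal N\subseteq\partial\M_2\times\partial\M_2$ be the set of pairs $(c_+,c_-)$ lying in two limbs that are not conjugate.

\begin{theorem}\label{thm:main}
Every non-empty open subset of $\mathcal N$ contains uncountably many pairs $(c_+,c_-)$ such that
\begin{itemize}
\item $P_\pm$ are non-renormalizable and $K_\pm$ are dendrites;
\item $P_\pm$ are topologically mateable;
\item the topological mating is not conjugate to a rational map.
\end{itemize}
\end{theorem}

The last two assertions follow from sharper statements about the pairs constructed in \S\ref{sec:construction}.

\begin{theorem}\label{thm:top}
For each pair constructed in \S\ref{sec:construction}, there is a constant $D$ such that every ray class is a tree of diameter at most $D$.
\end{theorem}

A \emph{weak mating} of $P_\pm$ is a pair $(F,h)$, where $F$ is a quadratic rational map and $h:S\to\hat\C$ is a continuous surjection such that
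\begin{itemize}
\item $h\circ g=F\circ h$;
\item $h$ is constant on every closed ray;
\item every fiber of $h$ is connected.
\end{itemize}
A conformal mating is a weak mating whose non-trivial fibers are the ray classes.

\begin{theorem}\label{thm:weak}
The pairs constructed in \S\ref{sec:construction} have no weak mating.
\end{theorem}

Here is the idea. We choose the two critical values so that one is carried to the other by a ray connection after $N$ steps, and so that their orbits return to a small Cantor set $\Lambda\subseteq\T$. This set is coded by four letters. Some of its points are identified by $P_+$ and others by $P_-$. Neither family of identifications connects $\Lambda$, but together they do. As a result, a weak mating must have a polynomial-like restriction, hybrid equivalent to some $z^4+c$, whose Julia set is the image of $\Lambda$.

A substitution on the four letters then forces $c$ into a nested sequence of satellite limbs, each very close to the root of the previous one. For such $c$, the dividing periodic points stay a definite distance from the critical value. In the mating, the angles of these same points converge to the angle of the critical value. This contradicts the continuity of $h$.

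\subsection*{Notes and discussions}
Besides the post-critically finite case, conformal matings in degree two are known for geometrically finite pairs \cite{HT04}, for pairs with Siegel disks of bounded type or parabolic points \cite{YZ01,FY23}, and for large classes of matings with the basilica \cite{AY09,Dud11}. See \cite{BEK12,PM12} for surveys.

In higher degree, a topological mating can carry a Thurston obstruction \cite{ST00}. Our examples are of a different kind, since all nearby post-critically finite pairs are conformally mateable. To our knowledge, no topologically mateable quadratic pair was known not to be conformally mateable. Jung \cite{Jun17} found geometrically infinite pairs with bounded ray classes, and non-Hausdorff matings in conjugate limbs. Ray connections in the post-critically finite case are studied in \cite{Lou26,Ven26}.

Several ingredients are borrowed. The tower of \S\ref{sec:tower} is the quartic version of the Douady--Hubbard example of a non-locally connected Julia set \cite{Mil00a,Sor00}. Henriksen \cite{Hen03} used such examples to disprove combinatorial rigidity for cubic polynomials. The appearance of small Multibrot sets near Misiurewicz parameters is a classical phenomenon \cite{DH85,McM00}. Critical relations in matings are used in \cite{Jun17} to exhibit discontinuity of mating, a phenomenon discovered by Epstein (see \cite{BEK12}). The paths of \S\ref{sec:hidden} form a geometric coding tree in the sense of Przytycki \cite{Prz86}.

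Both of our polynomials have recurrent critical points, and the return times grow very fast. We do not decide whether topological mateability implies conformal mateability when one of the two polynomials is geometrically finite.

\subsection*{Outline of the paper}
Background and a lemma on fibers are in \S\ref{sec:prelim}. The quartic tower is built in \S\ref{sec:tower}, and the symbolic model in \S\ref{sec:model}. The polynomials are defined in \S\ref{sec:construction}. Theorem \ref{thm:top} is proved in \S\ref{sec:classes}, and Theorems \ref{thm:weak} and \ref{thm:main} in \S\ref{sec:hidden}.

\section{Leaves and weak matings}\label{sec:prelim}
In this section we recall how the landing pattern of rays is read from angles, and show that the fibers of a weak mating contain few angles.

\subsection*{Leaves}
Fix $\tau\in\T$, called the \emph{threshold}. Its two preimages under $\sigma$ cut $\T$ into two closed half circles. An \emph{itinerary} of $s$ is a sequence of these half circles whose term at time $n\ge0$ contains $\sigma^n(s)$. A pair $\{s,s'\}$ with a common itinerary is a \emph{$\tau$-leaf}. We allow $s=s'$. The following are immediate.
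\begin{enumerate}[label=(L\arabic*)]
\item Let $\{s,s'\}$ be a $\tau$-leaf, with $s,s'$ represented in $[\tau-1,\tau]$. The $\tau$-leaves mapping onto it are $\{\frac s2,\frac{s'}2\}$ and $\{\frac{s+1}2,\frac{s'+1}2\}$. For $\tau$ itself, both representatives are allowed.
\item If $J$ is an arc, $\tau\notin\sigma(J)$, and the ends of $\sigma(J)$ form a $\tau$-leaf, then so do the ends of $J$.
\item If $\tau_n\to\tau$, then a limit of $\tau_n$-leaves is a $\tau$-leaf.
\end{enumerate}

Let $\tau_1<\tau_2$ be the root angles of a hyperbolic component of $\M_2$ of period $m\geq2$. An angle $\tau$ is \emph{tuned with period $m$} if, for some such component, its binary expansion is a concatenation of the repeating blocks of $\tau_1$ and $\tau_2$. In that case $\{\tau_1,\tau_2\}$ is a $\tau$-leaf and $\sigma^m(\tau)\in[\tau_1,\tau_2]$. Moreover, the itinerary $(\nu_j)$ of $\tau$ satisfies $\nu_{j+m}=\nu_j$ unless $m$ divides $j+1$ (see \cite{Mil00b}).

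The next theorem combines Yoccoz's theorems \cite{Hub93} with the standard description of quadratic laminations \cite{BK92,Kiw05,Thu09}.

\begin{theorem}\label{thm:quad}
Suppose that $\tau\neq0$ is dyadic, or that $\tau$ is not tuned and its itinerary is not eventually periodic. Then the parameter ray of angle $\tau$ lands at a point $c$, the Julia set of $z^2+c$ is a dendrite, and the dynamic ray of angle $\tau$ lands at $c$. In the second case $z^2+c$ is non-renormalizable.

The two rays of a $\tau$-leaf land together. Only finitely many rays land at any point, and any two of them are joined by a chain of at most two $\tau$-leaves. They form a $\tau$-leaf if the orbit of the point avoids the critical point.
\end{theorem}

A dyadic ray is the only ray at its landing point, unless the orbit of that point contains the critical point.

From now on, $P_+$ and $P_-$ have parameter angles $\tau^+$ and $-\tau^-$ as in Theorem \ref{thm:quad}. In the coordinate of the equator, the identifications in $K_\pm$ are then given by $\tau^\pm$-leaves, which we call \emph{$\pm$ leaves}. For $X\subseteq S$, put
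\[
\Theta(X)=\{s\in\T: R_s\cap X\ne\emptyset\}.
\]
Every point lies on a closed ray, $x\mapsto\Theta(x)$ is upper semicontinuous, and $\Theta(g(X))=\sigma(\Theta(X))$.

We use two results on matings.

\begin{theorem}[Rees, Shishikura, Tan Lei \cite{Ree92,Shi00,Tan92}]\label{thm:rst}
Post-critically finite quadratic polynomials that are not in conjugate limbs are conformally mateable.
\end{theorem}

\begin{prop}[Epstein; see \cite{PM12} and {\cite[Proposition 2.5]{Jun17}}]\label{prop:epstein}
If the ray classes are trees of uniformly bounded diameter, then the topological mating exists and is a branched covering of the sphere. If the topological mating exists, then no ray class contains a cycle.
\end{prop}

\subsection*{Fibers of weak matings}
Call a continuum $X\subseteq S$ \emph{thin} if $\Theta(X)$ has box dimension zero. Finite connected unions of closed rays are thin.

\begin{lem}\label{lem:fiber}
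Let $(F,h)$ be a weak mating and $\gamma=h|_\T$.
\begin{enumerate}
\item The Julia set of $F$ is $\hat\C$.
\item $F^{-1}(\gamma(2s))=\{\gamma(s),\gamma(s+\frac12)\}$ for all $s$. In particular $h$ sends the critical points of $g$ to critical points of $F$.
\item Every fiber of $h$ is thin.
\item For each $\eta>0$ there is $n_\eta$ such that $|\gamma^{-1}(z)|\le n_\eta$ whenever the orbit of $z$ stays at distance at least $\eta$ from the critical values of $F$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $\gamma$ is onto, so every open set contains the image of an arc. Some iterate of the open set is therefore $\hat\C$. This proves (1).

Let $z=\gamma(2s)$ have two preimages $z_1\ne z_2$. The components of $g^{-1}(h^{-1}(z))$ are $h^{-1}(z_1)$ and $h^{-1}(z_2)$. Since $g$ is open, each of them maps onto $h^{-1}(z)$, so each contains one of $s$ and $s+\frac12$. This proves (2), as the case of a critical value is trivial.

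Call $z$ \emph{$\eta$-regular} if it is at distance at least $\eta$ from the critical values. The two preimages of such a point are a definite distance apart. By (2) and uniform continuity, there is $n_\eta$ with the following property. If $F(z')$ is $\eta$-regular and $J$ is an arc of length at most $1/n_\eta$, then at most one component of $\sigma^{-1}(J)$ meets $\gamma^{-1}(z')$.

Cover $\T$ by $n_\eta$ such arcs and pull them back along the orbit of $z$. Then $\gamma^{-1}(z)$ is covered by $2^{b}n_\eta$ arcs of length at most $2^{-n}$, where $b$ counts the points among $F(z),\dots,F^n(z)$ that are not $\eta$-regular. This gives (4). By (1), no critical value is periodic. So for any $L$, we have $b\le 2+2n/L$ once $\eta$ is small. This gives (3).
\end{proof}

\section{Satellite towers for $z^4+c$}\label{sec:tower}
In this section we build the analytic obstruction. Let $Q_c(z)=z^4+c$, with connectedness locus $\M_4$. External angles of $Q_c$ are written in base $4$. We need the following facts. For the first three see \cite{EMS16,Sch04}. The last is the Pommerenke--Levin--Yoccoz inequality \cite{Hub93}.
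\begin{enumerate}[label=(M\arabic*)]
\item The parameter ray of a periodic angle $\vartheta$ lands at a point $c(\vartheta)$. The polynomial $Q_{c(\vartheta)}$ has a parabolic cycle and no other non-repelling cycle.
\item Let $c\in\M_4$, and suppose at least three rays land at a repelling periodic point. Then the rays landing on its orbit form a single cycle. Let $\vartheta,\vartheta'$ bound the shortest arc cut out by the rays at any one point of the orbit. Then $c(\vartheta)=c(\vartheta')$, and $c$ lies in the wake bounded by these two parameter rays. For $Q_{c(\vartheta)}$, the rays $\vartheta,\vartheta'$ land at a common parabolic point.
\item The fiber of $\M_4$ at $c(\vartheta)$ is trivial. Hence, if both angles of a wake tend to $\vartheta$, then the part of $\M_4$ in the closed wake tends to $c(\vartheta)$.
\item Let $c\in\M_4$, and let $\mu$ be the multiplier of a repelling fixed point of $Q_c^m$. If its rays have period $t$ under $Q_c^m$, then $\log|\mu|\le 2m\log4/t$.
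\end{enumerate}

Let $t_1,t_2,\dots$ be integers, all at least $10$, and put $\kappa_n=t_1\cdots t_n$. Define substitutions on digits by
\begin{equation}\label{eq:rho}
\varrho_n:\quad 0\mapsto0^{t-2}10,\quad 1\mapsto0^{t-1}3,\quad 2\mapsto0^{t-2}12,\quad 3\mapsto0^{t-1}1\qquad(t=t_n).
\end{equation}
Let $U_n,W_n,V_n$ be the images of $0,1,3$ under $\varrho_1\circ\dots\circ\varrho_n$. These words have length $\kappa_n$, and with $t=t_{n+1}$,
\[
U_{n+1}=U_n^{t-2}W_nU_n,\qquad V_{n+1}=U_n^{t-1}W_n,\qquad W_{n+1}=U_n^{t-1}V_n.
\]
For $n\geq1$ they all begin with $00$, and $33$ does not occur in any concatenation of them. The word $U_n$ ends in $0$, while $V_n$ and $W_n$ do not.

Put $\vartheta_n=0.\overline{U_n}$ and $\vartheta'_n=0.\overline{V_n}$. Say that $c\in\M_4$ is \emph{$n$-joined} if the rays $\vartheta_n$ and $\vartheta_n'$ of $Q_c$ land at a common repelling periodic point $z_n(c)$.

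\begin{prop}\label{prop:tower}
Suppose each $t_{n+1}$ is large enough in terms of $t_1,\dots,t_n$. Then there is $\eta>0$ such that every $c\in\M_4$ that is $n$-joined for all $n$ satisfies
\[
|z_n(c)-c|\ge\eta\quad\text{for all }n\ge2.
\]
\end{prop}

\begin{lem}\label{lem:closest}
For $n\geq 1$, the angle $\vartheta'_{n+1}$ has exact period $\kappa_{n+1}$, and $\{\vartheta_{n+1},\vartheta'_{n+1}\}$ is the closest pair of angles in its cycle.
\end{lem}

\begin{proof}
The word $U_1$ is primitive, so by induction we may assume that $U=U_n$ is. Write $W=W_n$, $\kappa=\kappa_n$ and $t=t_{n+1}$. The angles $\vartheta_{n+1}$ and $\vartheta'_{n+1}$ share $(t-2)\kappa+2$ digits.

Take two shifts of $(U^{t-1}W)^\infty$, by different amounts modulo $t\kappa$, that are at least as close as this pair. Since $33$ does not occur, two shifts that first differ at the $m$-th digit are more than $4^{-m-2}$ apart. So our two shifts share their first $(t-2)\kappa$ digits.

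At most one block $W$ of each shift meets this window. As $t\geq10$, the window contains $2\kappa$ consecutive digits avoiding both blocks. Since $U$ is primitive, both amounts are congruent modulo $\kappa$ to the same $i\in[0,\kappa)$.

Now $U$ and $W$ have different last digits, so no block $W$ ends inside the window. The two shifts therefore have $W$ as block number $t-1$ and block number $t$. They are $4^i\vartheta_{n+1}$ and $4^i\vartheta'_{n+1}$, at distance $4^i|\vartheta_{n+1}-\vartheta'_{n+1}|>0$. Both claims follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tower}]
Let $c_n=c(\vartheta_n)$, with parabolic cycle $\mathcal O_n$. Put $2\eta=\dist(c_1,\mathcal O_1)$. This is positive because the critical value $c_1$ lies in the Fatou set.

Fix $t_1,\dots,t_n$ and let $t=t_{n+1}\to\infty$. Suppose $c$ is $(n+1)$-joined. Since $4^{\kappa_n}\vartheta'_{n+1}=\vartheta_{n+1}$, the point $z_{n+1}(c)$ is fixed by $Q_c^{\kappa_n}$, and its rays have period $t$ under this map.

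By Lemma \ref{lem:closest} and (M2), $c$ lies in the wake bounded by $\vartheta_{n+1}$ and $\vartheta'_{n+1}$. The root of this wake is $c_{n+1}$, and the period of $\mathcal O_{n+1}$ divides $\kappa_n$. Both angles tend to $\vartheta_n$, so $c$ and $c_{n+1}$ tend to $c_n$ by (M3).

By (M4), the multiplier of $z_{n+1}(c)$ under $Q_c^{\kappa_n}$ tends to the unit circle. So every limit of $z_{n+1}(c)$, or of points of $\mathcal O_{n+1}$, is a non-repelling periodic point of $Q_{c_n}$. By (M1) it lies in $\mathcal O_n$.

Put $\varepsilon_n=2^{-n-1}\eta$. For all large $t_{n+1}$ and every $(n+1)$-joined $c$, we conclude:
\begin{itemize}
\item $c$ and $c_{n+1}$ are within $\varepsilon_n$ of $c_n$;
\item $z_{n+1}(c)$ and all points of $\mathcal O_{n+1}$ are within $\varepsilon_n$ of $\mathcal O_n$.
\end{itemize}
If $c$ is $n$-joined for all $n$, then summing gives $|c-c_1|\le\eta/2$ and $\dist(z_n(c),\mathcal O_1)\le\eta/2$ for $n\geq2$.
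\end{proof}

We fix a sequence $(t_n)$ as in Proposition \ref{prop:tower}. There are uncountably many choices.

\section{A four letter model}\label{sec:model}
In this section we describe the combinatorics of the Cantor set $\Lambda$. Consider sequences $x=x_1x_2\cdots$ in the letters $\tA<\tB<\tC<\tD$, ordered lexicographically. The \emph{$j$-th tail} of $x$ is $x_{j+1}x_{j+2}\cdots$, for $j\geq1$. Define two involutions of the alphabet,
\[
\pi_+=(\tA\,\tB),\qquad \pi_-=(\tA\,\tD)(\tB\,\tC).
\]

Fix a sequence $\omega$, the \emph{threshold}. We say that $x,x'$ form a \emph{$\pm$ pair} if for every $j$:
\begin{itemize}
\item $x'_j=x_j$ when the two $j$-th tails lie strictly on the same side of $\omega$;
\item $x'_j=\pi_\pm(x_j)$ when they lie strictly on opposite sides;
\item one of these two equalities holds when one of the tails equals $\omega$.
\end{itemize}

Suppose no tail of $x$ equals $\omega$. Let $\epsilon_j=1$ if the $j$-th tail is greater than $\omega$, and $\epsilon_j=0$ otherwise. The \emph{$\pm$ code} of $x$ is the sequence $(\pi_\pm^{\epsilon_j}(x_j))_j$. Two such sequences form a $\pm$ pair exactly when they have the same $\pm$ code. The \emph{digit sequence} $\delta(x)$ is obtained from the $+$ code by writing
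\[
0\text{ for }\tA,\qquad 1\text{ for }\tC,\qquad 2\text{ for }\tB,\qquad 3\text{ for }\tD.
\]
Finally, let $\chi_+(x)$ and $\chi_-(x)$ be the binary sequences recording whether $x_j\in\{\tC,\tD\}$ and whether $x_j\in\{\tA,\tD\}$, respectively.

Define order reversing substitutions
\[
\iota_n:\quad \tA\mapsto\tB^{t-2}\tC\tB,\quad \tB\mapsto\tB^{t-2}\tC\tA,\quad \tC\mapsto\tB^{t-1}\tD,\quad \tD\mapsto\tB^{t-1}\tC\qquad(t=t_n).
\]
The word $\iota_n(\tB)$ begins with $\tB$. So there are unique sequences $\omega^{(n)}$, $n\ge0$, all beginning with $\tB$, such that $\omega^{(n-1)}=\iota_n(\omega^{(n)})$. Our threshold is $\omega=\omega^{(0)}$.

\begin{prop}\label{prop:model}
The threshold $\omega$ has the following properties.
\begin{enumerate}
\item Neither $\chi_+(\omega)$ nor $\chi_-(\omega)$ is eventually periodic.
\item The periodic sequences $a_n=\iota_1\cdots\iota_n(\tA^\infty)$ and $d_n=\iota_1\cdots\iota_n(\tD^\infty)$ form a $-$ pair and converge to $\omega$. They satisfy $\delta(a_n)=U_n^\infty$ and $\delta(d_n)=V_n^\infty$.
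\item If $x\ne x'$ form a $+$ pair, then for some $j\ge1$ both $j$-th tails equal $\omega$.
\end{enumerate}
\end{prop}

\begin{lem}\label{lem:subst}
Suppose no tail of $x$ equals $\omega^{(n)}$. Take the codes of $x$ with threshold $\omega^{(n)}$, and those of $\iota_n(x)$ with threshold $\omega^{(n-1)}$. Then the $-$ code of $x$ determines that of $\iota_n(x)$, and $\delta(\iota_n(x))=\varrho_n(\delta(x))$.
\end{lem}

\begin{proof}
The threshold $\omega^{(n-1)}$ begins with $\tB^{t-2}\tC\tA$, and every block of $\iota_n(x)$ begins with $\tB^{t-2}$. Consider the block $\iota_n(x_j)$, and let $\epsilon=\epsilon_j$ be the sign computed for $x$. Direct comparison with the threshold gives the signs of the $t$ letters of the block:
\[
\begin{array}{ll}
1,\dots,1,0,1-\epsilon&\text{for }\tB^{t-2}\tC\tB\text{ and }\tB^{t-2}\tC\tA,\\
1,\dots,1,1,1-\epsilon&\text{for }\tB^{t-1}\tD\text{ and }\tB^{t-1}\tC.
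\end{array}
\]
The last sign is $1-\epsilon$ because $\iota_n$ reverses order.

The last letter of the block is $\lambda(x_j)$, where $\lambda=(\tA\,\tB)(\tC\,\tD)$ commutes with $\pi_-$. So the $-$ code of the block is $\tC^{t-1}$ followed by $\pi_-\lambda(\pi_-^\epsilon(x_j))$. This proves the first claim.

The $+$ code of the block is $\tA^{t-2}\tC\,\pi_+^\epsilon(x_j)$ if $x_j\in\{\tA,\tB\}$. It is $\tA^{t-1}\tD$ if $x_j=\tC$, and $\tA^{t-1}\tC$ if $x_j=\tD$. In digits, this is \eqref{eq:rho}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
(1) Each $\omega^{(n)}$ contains $\tA$, $\tB$ and $\tC$ infinitely often. On $\chi_-$, the substitution $\iota_n$ acts by $0\mapsto0^{t-1}1$ and $1\mapsto0^t$. On $\chi_+$ it acts by $0\mapsto0^{t-2}10$ and $1\mapsto0^{t-1}1$.

The symbol $1$ in the first case, and the word $10^t1$ in the second, occur infinitely often and only in one residue class modulo $t$. So an eventual period of $\chi_\pm(\omega^{(n-1)})$ is $t_n$ times an eventual period of $\chi_\pm(\omega^{(n)})$. An eventual period of $\chi_\pm(\omega)$ would then be divisible by every $\kappa_n$.

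(2) With threshold $\omega^{(n)}$, both $\tA^\infty$ and $\tD^\infty$ have $-$ code $\tA^\infty$. Their digit sequences are $0^\infty$ and $3^\infty$. Now apply Lemma \ref{lem:subst} $n$ times. The sequences $a_n$, $d_n$ and $\omega$ all begin with $\iota_1\cdots\iota_{n-1}(\tB)$.

(3) The substitution $\varrho_n$ produces the digit $2$ only at the end of $\varrho_n(2)$. By Lemma \ref{lem:subst}, the digit $2$ cannot occur in $\delta(\omega)$ before position $\kappa_n$, for any $n$. So it never occurs. This means:
\begin{equation}\label{eq:good}
\begin{gathered}
\text{in $\omega$, the tail after each $\tA$ is less than $\omega$,}\\
\text{and the tail after each $\tB$ is greater than $\omega$.}
\end{gathered}
\end{equation}

Below, ``between'' allows equality. We claim that if $\omega$ lies between the members of a $+$ pair $y,y'$, then $\chi_+(\omega)=\chi_+(y)$.

Let $z$ be $\omega$ or one of its tails, lying between the members of a $+$ pair. The three first letters either coincide or all lie in $\{\tA,\tB\}$. So it suffices to show that the first tail $z_*$ of $z$ lies between the first tails of the pair. This is clear if the three letters coincide. Otherwise the pair is $\tA u,\tB u'$, with $\omega$ between $u$ and $u'$. If $z=\tA z_*$, then $u\le z_*<\omega$ by \eqref{eq:good}, and so $\omega\le u'$. If $z=\tB z_*$, then $\omega<z_*\le u'$, and so $u\le\omega$. In both cases $u\le z_*\le u'$. The claim follows.

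Now let $x,x'$ be a $+$ pair with $x_j\ne x'_j$. Then $\omega$ lies between their $j$-th tails $y,y'$. If $y\ne y'$, then $\omega$ also lies between a later pair of tails. Applying the claim to both pairs shows that $\chi_+(\omega)$ is periodic, contrary to (1). So $y=y'=\omega$.
\end{proof}

\section{Construction of the polynomials}\label{sec:construction}
In this section we place the model of \S\ref{sec:model} in the circle, near a dyadic pair of thresholds.

\subsection{The base pair}
Fix a non-empty open set $\mathcal V\subseteq\mathcal N$. Misiurewicz points are dense in $\partial\M_2$ and have trivial fibers \cite{Sch04}. So there is an open set of pairs $(\tau^+,\tau^-)$ for which the parameter rays of angles $\tau^+$ and $-\tau^-$ accumulate only on pairs in $\mathcal V$. In this open set choose a pair of distinct dyadic angles $\alpha_0,\beta_0\in(0,1)$ with the same denominator in lowest terms. For large $N$, put
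\[
\beta=\beta_0+\frac{\alpha_0-1}{2^N},\qquad \alpha=\alpha_0+\frac{\beta-1}{2^N}.
\]
Then $\sigma^N(\alpha)=\beta$. We call $(\alpha,\beta)$ the \emph{base pair}.

\begin{lem}\label{lem:chain}
Fix $N$ large. For all large $k$ there are angles $x_\tA<x_\tB<x_\tC<x_\tD$ in $\sigma^{-k}(\beta)$, tending to $\beta$ as $k\to\infty$, with the following properties.
\begin{enumerate}
\item $\{x_\tA,x_\tD\}$ and $\{x_\tB,x_\tC\}$ are $\beta$-leaves, and $\{x_\tA,x_\tB\}$ is an $\alpha$-leaf.
\item $\sigma^{k-N-1}$ sends $x_\tA$ and $x_\tB$ to the two preimages of $\alpha$. The map $\sigma^{k-1}$ sends $x_\tA,x_\tB$ to one preimage of $\beta$, and $x_\tC,x_\tD$ to the other.
\item For $0<j<k$, the angles $\sigma^j(x_X)$ stay a distance independent of $k$ away from $\beta$. The same holds for $\alpha$, except that $\sigma^{k-N}(x_\tA)=\sigma^{k-N}(x_\tB)=\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
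Consider the angles $\sigma^j(\xi)$, $\xi/2^j$ and $(\xi-1)/2^j$, for $j\ge1$ and $\xi\in\{\alpha_0,\beta_0\}$. They form a compact set. Comparing denominators, this set contains neither $\alpha_0$ nor $\beta_0$. For large $N$, this justifies the uses of (L2) in the next two paragraphs.

By (L1), $\{(\tau-1)/2^j,\tau/2^j\}$ is a $\tau$-leaf for all $\tau\in(0,1)$ and $j\geq 1$. Put $\alpha'=\alpha_0+\beta/2^N$ and
\begin{align*}
y_\tA&=\beta_0+\frac{\alpha-1}{2^N},& y_\tD&=\beta_0+\frac{\alpha'-1}{2^N},\\
y_\tB&=\beta_0+\frac{\alpha}{2^N},& y_\tC&=\beta_0+\frac{\alpha'}{2^N}.
\end{align*}
Pulling back along the orbits of $\alpha_0$ and $\beta_0$ by (L2), we find that $\{\alpha,\alpha'\}$ is a $\beta$-leaf and $\{y_\tA,y_\tB\}$ is an $\alpha$-leaf. Pulling back the short leaf $\{\alpha,\alpha'\}$ by (L2), we find that $\{y_\tA,y_\tD\}$ and $\{y_\tB,y_\tC\}$ are $\beta$-leaves.

Since $\alpha<\alpha_0<\alpha'$, we have $y_\tA<\beta<y_\tD<y_\tB<y_\tC$. Put
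\[
e_\tA=y_\tA-1,\quad e_\tB=y_\tB-1,\quad e_\tC=y_\tC-1,\quad e_\tD=y_\tD,
\]
so that $e_\tA<e_\tB<e_\tC<0<e_\tD$. By (L1), $\{e_\tA/2^j,e_\tD/2^j\}$ and $\{e_\tB/2^j,e_\tC/2^j\}$ are $\beta$-leaves for all $j\geq1$. For the first pair, note that the representatives in $[\beta-1,\beta]$ are $y_\tA$ and $y_\tD-1$, and take the second lift in (L1) at the first step. By (L2), $\{e_\tA/2^j,e_\tB/2^j\}$ is an $\alpha$-leaf.

Define $x_X=\beta+e_X/2^{k-2N}$. The angles $\sigma^j(\beta)$, $j\geq1$, differ from $\alpha$ and $\beta$. So for large $k$, (L2) gives (1). Statement (2) holds because $\sigma^{k-2N}(x_X)=y_X$.

Up to an error tending to $0$, the angles in (3) lie in a fixed compact set. It consists of the angles $\sigma^j(\beta)$ for $j\geq1$, the angles $e_X/2^j$ for $j\geq0$, and the angles $\sigma^j(y_X)$ for $0<j<2N$. Each of these is a strict image or a strict preimage of the non-periodic angle $\beta$, so none equals $\beta$. The only ones sent to $\beta$ by $\sigma^N$ are $\sigma^N(y_X)\in\{\alpha,\alpha'\}$. This gives (3).
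\end{proof}

By Theorem \ref{thm:rst}, the polynomials with thresholds $(\alpha,\beta)$ have a conformal mating $F_0$. Let $\gamma_0:\T\to\hat\C$ be the corresponding semiconjugacy. The orbit of $\beta$ contains no preimage of $\alpha$ or $\beta$. So the ray $\beta$ is alone at both of its landing points, and
\begin{equation}\label{eq:tip}
\gamma_0^{-1}(\gamma_0(\beta))=\{\beta\}.
\end{equation}

\subsection{The Cantor set}
Let $\varphi_X(y)=x_X+2^{-k}(y-\beta)$, an inverse branch of $\sigma^k$. By Lemma \ref{lem:chain}(3), we can fix a small open interval $I$ centered at $\beta$, independent of $k$, such that the following holds for $I'=\alpha+2^{-N}(I-\beta)$ and all large $k$:
\begin{equation}\label{eq:avoid}
\begin{gathered}
\text{for $0<j<k$, the arc $\sigma^j\varphi_X(\bar I)$ is disjoint from $\bar I$ and from $\bar I'$,}\\
\text{except that }\sigma^{k-N}\varphi_\tA(\bar I)=\sigma^{k-N}\varphi_\tB(\bar I)=\bar I'.
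\end{gathered}
\end{equation}
We also require that $\bar I$, $\bar I'$ and $\{0\}$ be disjoint.

View $\hat\C$ as the unit sphere in $\R^3$. By \eqref{eq:tip}, we can fix $r>0$ and an interval $I_0=[\ell,\ell']$ centered at $\beta$ such that
\begin{equation}\label{eq:r}
\gamma_0(I_0)\subseteq B(\gamma_0(\beta),r),\qquad \gamma_0^{-1}\big(B(\gamma_0(\beta),2r)\big)\subseteq I.
\end{equation}
For large $k$, the four arcs $\varphi_X(\bar I)$ are disjoint and lie in the interior of $I_0$.

Let $\Lambda$ be the attractor of the four maps $\varphi_X$. We identify a sequence $x$ with the angle $\lim_n\varphi_{x_1}\circ\dots\circ\varphi_{x_n}(\beta)$ in $\Lambda$. This identification preserves order and conjugates the shift to $\sigma^k$. Let $\theta\in\Lambda$ be the angle of $\omega$, and define
\[
\tau^-=\theta,\qquad \tau^+=\alpha+2^{-N}(\theta-\beta).
\]
Thus $\sigma^N(\tau^+)=\theta$. By \eqref{eq:avoid}, $\sigma^j(\theta)\in I$ only if $k$ divides $j$.

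\begin{lem}\label{lem:lift}
Let $y,y'\in I$.
\begin{enumerate}
\item The angles in $\sigma^{-k}(y')$ that share their first $k$ symbols with $\varphi_X(y)$, for the threshold $\tau^\pm$, are the following:
\begin{itemize}
\item $\varphi_X(y')$, if $y,y'$ lie strictly on the same side of $\theta$;
\item $\varphi_{\pi_\pm(X)}(y')$, if they lie strictly on opposite sides;
\item both of these, if $y$ or $y'$ equals $\theta$.
\end{itemize}
In particular, two angles of $\Lambda$ form a $\pm$ leaf if and only if they form a $\pm$ pair.
\item The $\tau^-$-symbol of $\varphi_X(y)$ at time $k-N-1$ records whether $X\in\{\tA,\tD\}$. Its $\tau^+$-symbol at time $k-1$ records whether $X\in\{\tC,\tD\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Move the thresholds continuously from $(\alpha,\beta)$ to $(\tau^+,\tau^-)$ inside $I'\times I$. By \eqref{eq:avoid}, for $0\le j<k$ the arc $\sigma^j\varphi_X(I)$ never meets the preimages of a threshold, with two exceptions. These are $j=k-1$ for $\tau^-$, and $j=k-N-1$ with $X\in\{\tA,\tB\}$ for $\tau^+$.

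At all other times, $\varphi_X(y)$ has the symbol that $x_X$ has for the base pair. By Lemma \ref{lem:chain}(1), this symbol is unchanged when $X$ is replaced by $\pi_\pm(X)$. At an exceptional time, the arcs for $X$ and $\pi_\pm(X)$ are antipodal, and each crosses from one half circle to the other at $y=\theta$. So the symbol changes when $y$ crosses $\theta$, and also when $X$ is replaced by $\pi_\pm(X)$.

An angle is determined by its image and its symbol, unless that image is the threshold. This gives (1). Statement (2) follows from Lemma \ref{lem:chain}(1) and (2), as antipodal angles lie in different half circles.
\end{proof}

\begin{prop}\label{prop:nonren}
For large $k$, the angles $\tau^\pm$ are not tuned, and their itineraries are not eventually periodic.
\end{prop}

\begin{proof}
By Lemma \ref{lem:lift}(2), the itinerary of $\tau^-$ spells $\chi_-(\omega)$ at the times $jk-N-1$, $j\geq1$. The itinerary of $\tau^+$ spells $\chi_+(\omega)$ at the times $jk+N-1$. Proposition \ref{prop:model}(1) gives the second claim.

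Suppose that for arbitrarily large $k$ the angle $\tau^-$ is tuned, with period $m$ and root angles $\tau_1<\tau_2$. As $k\to\infty$ it tends to the dyadic angle $\beta$, so it has longer and longer runs of equal binary digits. The tuning blocks are not constant, so $m\to\infty$.

One of $\tau_1,\tau_2$ is within $2^{-m}$ of $\tau^-$. By (L3) and \eqref{eq:tip}, both tend to $\beta$. Hence $\sigma^m(\theta)\in I$, and $k$ divides $m$. But $m$ does not divide $jk-N$, so $\chi_-(\omega)$ is periodic. This is a contradiction.

The same argument applies to $\tau^+$. The ray $\alpha$ is the only ray landing at the critical value of the first base polynomial. So we get $\sigma^m(\tau^+)\in I'$, and again $\sigma^m(\theta)\in I$.
\end{proof}

By Theorem \ref{thm:quad}, the thresholds $\tau^\pm$ define non-renormalizable polynomials $P_\pm$ with dendrite Julia sets. For large $N$ and $k$, the pair $(c_+,c_-)$ lies in $\mathcal V$. These are our examples, with $k$ large enough for the next lemma as well. No bound on $k$ depends on the sequence $(t_n)$.

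\subsection{Thin continua are small}

\begin{lem}\label{lem:small}
For large $k$, if $X\subseteq S$ is a thin continuum and $\Theta(X)$ meets $I_0$, then $\Theta(X)\subseteq I$.
\end{lem}

\begin{proof}
Put $Y(X)=\gamma_0(\Theta(X))$, so that $Y(g(X))=F_0(Y(X))$. By \eqref{eq:r}, it suffices to show that $\diam Y(X)\le r$ for thin $X$.

The map $F_0$ expands its orbifold metric. So after decreasing $r$ (for this proof only), every non-degenerate continuum in $\hat\C$ has an iterate of diameter greater than $r$. By compactness there are $m\geq1$ and $0<\varepsilon<r/80$ with the following property. If a compact set $Y\subseteq\hat\C$ has diameter at least $r/5$ and is within Hausdorff distance $2\varepsilon$ of a continuum in $\R^3$, then $\diam F_0^j(Y)>r$ for some $1\le j\le m$.

As $k\to\infty$, limits of $\pm$ leaves are leaves for the base pair, and $\gamma_0$ collapses those. So for large $k$ we have $\diam Y(\{x\})<\varepsilon$ for all $x\in S$. By upper semicontinuity and a partition of unity, there is a continuous map $H:S\to\R^3$ with
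\[
|H(x)-\gamma_0(s)|\le2\varepsilon\quad\text{for all }s\in\Theta(x).
\]

Call a continuum $X$ \emph{large} if $\diam Y(X)>r$. Such an $X$ contains two points $x_0,x_1$ with $|H(x_0)-H(x_1)|>r-4\varepsilon$. Let $X_i$ be the component of $\{x\in X:|H(x)-H(x_i)|\le r/4\}$ containing $x_i$. Then $H(X_i)$ reaches the boundary of this ball. Hence
\[
\diam Y(X_i)\ge r/5,\qquad \dist(Y(X_0),Y(X_1))\ge r/5.
\]
Each $X_i$ has a large image under one of $g,\dots,g^m$, so we can repeat the construction inside that image.

After $n$ rounds, we obtain $2^n$ angles in $\Theta(X)$. Any two of them have $\gamma_0$-images at distance at least $r/5$ at some time before $nm$. So they are at least $c\,2^{-nm}$ apart, with $c>0$ independent of $n$. Thus a large continuum is not thin.
\end{proof}

\section{Boundedness of ray classes}\label{sec:classes}
In this section we prove Theorem \ref{thm:top}. We first treat the classes that meet $\Lambda$. A \emph{star} is the union of all closed rays at one point.

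\begin{lem}\label{lem:inLambda}
The ray class of $\theta$ is the star at $c_-\in K_-$, and it contains no $\sigma^j(\theta)$ with $j\geq1$. Any ray class meeting $\Lambda$ has an iterate contained in a star.
\end{lem}

\begin{proof}
Let $Z$ be a finite connected union of closed rays that meets $\Lambda$. For all $j\geq0$, the set $\sigma^{jk}(\Theta(Z))$ meets $I_0$, so it lies in $I$ by Lemma \ref{lem:small}. The set $\Theta(Z)$ is connected by leaves. So Lemma \ref{lem:lift}(1) puts every $\sigma^{jk}(\Theta(Z))$ in $\bigcup_X\varphi_X(I)$. Hence $\Theta(Z)\subseteq\Lambda$.

By Proposition \ref{prop:model}(3), each non-degenerate $+$ leaf in $\Lambda$ is sent to $\theta$ by some $\sigma^{jk}$ with $j\ge1$. The critical value $c_-$ is not periodic. So no ray at $c_-$ belongs to such a leaf, and no $\sigma^j(\theta)$ with $j\geq1$ lands at $c_-$. This proves the first statement.

A class meeting $\Lambda$ that contains no non-degenerate $+$ leaf is a star. A class that contains one is eventually mapped into the class of $\theta$.
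\end{proof}

\begin{lem}\label{lem:eventually}
There is $D_0$ such that every finite connected union $Z$ of closed rays has an iterate that is a tree of diameter at most $D_0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:inLambda}, we may assume that no iterate of $\Theta(Z)$ meets $\Lambda$. Then no vertex of $Z$ is precritical. So two rays of $g^n(Z)$ share a vertex in $K_\pm$ exactly when they form a $\pm$ leaf. Let $\Sigma$ be the set of angles of the rays of $Z$. There are two cases.

\emph{Case (1): $\sigma^n(\Sigma)\subseteq I$ for only finitely many $n$.}
By Lemma \ref{lem:small}, $\sigma^n(\Sigma)$ avoids $I_0$ for all large $n$. It then also avoids the arc between $\alpha$ and $\tau^+$. So for large $n$, these angles have the same itineraries for $(\tau^+,\tau^-)$ as for the base pair. Therefore $g^n(Z)$ is isomorphic to a connected subgraph of a ray class of the base pair. It is a tree by Proposition \ref{prop:epstein}.

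The critical values of $F_0$ are $\gamma_0(\alpha)$ and $\gamma_0(\beta)$, and $F_0^N$ sends the first to the second. By \eqref{eq:tip}, an orbit of angles that avoids $I_0$ has its $\gamma_0$-image a definite distance from both. Lemma \ref{lem:fiber}(4), applied to $F_0$, bounds the number of rays in $g^n(Z)$.

\emph{Case (2): $\sigma^n(\Sigma)\subseteq I$ for infinitely many $n$.}
There are arbitrarily large such $n$ for which $\sigma^{n-k}(\Sigma)\not\subseteq\bigcup_X\varphi_X(I)$, since otherwise an iterate of $\Sigma$ would lie in $\Lambda$. Fix one. By Lemma \ref{lem:lift}(1) and connectedness, $\sigma^{n-k}(\Sigma)$ is disjoint from $\bigcup_X\varphi_X(I)$.

For $0\le j\le n$, define a graph $\Gamma_j$. Its vertices are the components of $\sigma^{-j}(I)$ that meet $\sigma^{n-j}(\Sigma)$. Two distinct vertices are joined by an edge labelled $\pm$ if some $\pm$ leaf in $\sigma^{n-j}(\Sigma)$ joins them. This graph is connected.

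Suppose a vertex of $\Gamma_j$ contains $\theta$, with $j>0$. Then $\sigma^j(\theta)\in I$, so $k$ divides $j$. The image of that vertex under $\sigma^{j-k}$ is a vertex of $\Gamma_k$ meeting $\Lambda$. It is one of the arcs $\varphi_X(I)$, which we have excluded. So $\theta$ can lie in a vertex only for $j=0$. Using \eqref{eq:avoid} and $\sigma^N(\tau^+)=\theta$, we see in the same way that $\tau^+$ can lie in a vertex only for $j=N$.

If no vertex contains $\tau^\pm$, then by (L1) the lifts of a $\pm$ leaf depend only on the arcs containing its ends, and a $\pm$ leaf inside one arc lifts inside one arc. So if $\Gamma_j$ is a tree and $j\neq0,N$, then $\Gamma_{j+1}$ embeds in $\Gamma_j$.

The graph $\Gamma_0$ is a point, so $\Gamma_1$ is at most a single edge, labelled $-$. The same then holds for $\Gamma_N$. At the next step, we get at most two copies of this edge, joined by one edge labelled $+$. Hence $\Gamma_n$ embeds in a path with three edges.

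For large $n$, each vertex of $\Gamma_n$ contains only one angle of $\Sigma$. So $Z$ is a tree with at most four rays.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
Let $Z$ be a finite connected union of closed rays, and let $T_0=g^n(Z)$ be the tree of Lemma \ref{lem:eventually}. Let $T_{j+1}$ be the component of $g^{-1}(T_j)$ containing $g^{n-j-1}(Z)$.

If $T_j$ is a tree containing no critical value of $g$, then $T_{j+1}$ is a copy of it. If it contains exactly one, then $T_{j+1}$ consists of two copies glued at a point.

No $\sigma^i(\theta)$ with $i\geq1$ lies in the class of $\theta$, and $\sigma^N(\tau^+)=\theta$. It follows that no $T_j$ contains both critical values, and that each critical value lies in at most one $T_j$. So $Z\subseteq T_n$ is a tree of diameter at most $4D_0$. As $Z$ is arbitrary, the same holds for every ray class.
\end{proof}

\section{A hidden renormalization}\label{sec:hidden}
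In this section we prove Theorem \ref{thm:weak}. Suppose that $(F,h)$ is a weak mating of $P_\pm$. Put $\gamma=h|_\T$, $G=F^k$ and $v=\gamma(\theta)$.

\subsection{A polynomial-like restriction}

\begin{prop}\label{prop:pl}
There are disks $\Omega'\Subset\Omega$ such that $G:\Omega'\to\Omega$ is polynomial-like of degree $4$, with a single critical point and with critical value $v$. Its filled Julia set $K$ is connected, and
\[
\gamma^{-1}(K)=\Lambda,\qquad \Omega'\subseteq\gamma(I_0)\subseteq\Omega.
\]
\end{prop}

\begin{proof}
By Lemmas \ref{lem:fiber}(3) and \ref{lem:small}, the continua $\gamma(I_0)$ and $\gamma(\T\setminus I)$ are disjoint. Let $\Omega$ be the component of $\hat\C\setminus\gamma(\T\setminus I)$ containing $\gamma(I_0)$. It is a disk, and $\gamma^{-1}(\Omega)\subseteq I$. Let $\Omega'$ be the component of $G^{-1}(\Omega)$ containing $v$.

The set $h^{-1}(\Omega')$ is connected, since $h$ has connected fibers. Its angles lie in $\sigma^{-k}(I)$. By Lemma \ref{lem:lift}(1), each of its points has either all or none of its angles in $\bigcup_X\varphi_X(I)$. The components of $\sigma^{-k}(\bar I)$ are disjoint closed arcs, so both conditions define relatively closed sets. Therefore
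\begin{equation}\label{eq:inside}
\gamma^{-1}(\Omega')\subseteq\textstyle\bigcup_X\varphi_X(I)\subseteq I_0 .
\end{equation}
In particular $\Omega'\subseteq\gamma(I_0)$, so $\Omega'\Subset\Omega$.

The four angles $\varphi_X(\theta)$ are joined by leaves, so they have a common image $z_*$. The connected sets $\gamma(\varphi_X(I_0))$ lie in $G^{-1}(\Omega)$ and contain $z_*$. One of them contains $v$. So all four lie in $\Omega'$.

By Lemma \ref{lem:fiber}(2) and \eqref{eq:inside}, the proper map $G:\Omega'\to\Omega$ has degree at most $4$. The $F$-orbit of $z_*$ meets critical points at the times $k-N-1$ and $k-1$. So the degree is $4$, the only critical point is $z_*$, and $\Omega'$ is a disk.

If $\gamma(s)\in K$, then \eqref{eq:inside} applies to every $\sigma^{jk}(s)$, so $s\in\Lambda$. Conversely, $\gamma(\Lambda)$ is an invariant subset of $\Omega'$. In particular $v\in K$, so $K$ is connected.
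\end{proof}

Shrink $\Omega$ to a smoothly bounded disk that still contains $\gamma(I_0)$, and shrink $\Omega'$ accordingly. By the straightening theorem \cite{DH85}, there is a quasiconformal embedding $\psi:\Omega\to\C$ with $\psi\circ G=Q_c\circ\psi$ on $\Omega'$, for some $c\in\M_4$. We have $\psi(v)=c$. Since $F$ has empty Fatou set, $K$ has no interior. So $Q_c$ has no parabolic cycle.

\subsection{External rays of the straightening}

\begin{prop}\label{prop:rays}
After possibly composing $\psi$ with complex conjugation and a rotation, the following holds. If $x\in\Lambda$ is periodic and $\delta(x)$ does not contain the digit $2$, then the ray of $Q_c$ with angle $0.\delta(x)$ lands at $\psi(\gamma(x))$.
\end{prop}

A \emph{$\pm$ path from $s$ to $s'$} is the image under $h$ of a path in $K_\pm$ joining the landing points of the rays $s$ and $s'$. It goes from $\gamma(s)$ to $\gamma(s')$. We need three facts about such paths.

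\begin{lem}\label{lem:paths}
\leavevmode
\begin{enumerate}
\item The set $\Omega\setminus K$ contains both a $+$ path and a $-$ path from $\ell$ to $\ell'$. It also contains $+$ paths from $\ell$ to $\varphi_\tA(\ell)$, to $\varphi_\tC(\ell)$ and to $\varphi_\tD(\ell)$.
\item Take a $\pm$ path in $\Omega\setminus K$ from $s$ to $s'$, with $s,s'\in I_0$. Its lift under $G$ starting at $\gamma(\varphi_X(s))$ is a $\pm$ path in $\Omega'\setminus K$. It ends at the angle $\varphi_{X'}(s')$ that has the same first $k$ symbols as $\varphi_X(s)$ for the threshold $\tau^\pm$.
\item Take a closed concatenation of $\pm$ paths in $\Omega\setminus K$, with end angles in $I_0$. Count the $+$ paths whose end angles pass from the left of $\theta$ to the right, and subtract those passing from the right to the left. Up to a sign depending only on $h$, the result is the winding number about $K$.
\end{enumerate}
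\end{lem}

\begin{proof}
(1) Let $s'$ be one of the listed end angles. Take the arc in $K_\pm$ between the landing points of $\ell$ and $s'$. Every point $w$ of this arc has an angle in $[\ell,s']$ and an angle in the complementary closed arc. The first angle shows that $h(w)\in\gamma(I_0)\subseteq\Omega$.

If $h(w)\in K$, then all angles of $w$ lie in $\Lambda$. So some $\pm$ leaf with ends in $\Lambda$ separates $\ell$ from $s'$. This is impossible for $s'=\ell'$ and for $s'=\varphi_\tA(\ell)$, since $\Lambda$ then lies on one side. It is impossible in the other two cases, since the first letters of a $+$ pair are equal or are $\tA$ and $\tB$.

(2) Lift the underlying path in $K_\pm$ by $P_\pm^k$. The image of the lift under $h$ lies in $\Omega'$ and avoids the only critical point of $G$ there. By Lemma \ref{lem:fiber}(2), the lift and its first $k-1$ iterates avoid the critical point of $P_\pm$. So none of them crosses the two rays landing at that critical point with angles in $\sigma^{-1}(\tau^\pm)$. The two ends therefore have the same first $k$ symbols, and Lemma \ref{lem:lift}(1) applies.

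(3) Join the underlying paths by closed rays to form a loop in $S\setminus\{\theta,0\}$. Each $\pm$ piece runs in one hemisphere, so the stated count is the winding number of this loop about $\theta$. A continuous surjection between $2$-spheres with connected fibers is a uniform limit of homeomorphisms \cite{You48}. So, up to a fixed sign, this is the winding number of the image loop in $\hat\C\setminus\{v,\gamma(0)\}$. Finally, $K$ is connected and contains $v$, while $\gamma(0)\notin\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rays}]
For a path $\rho$ in $\Omega\setminus K$, let $\Delta(\rho)$ be the change of the external angle of $Q_c$ along $\psi\circ\rho$. Lifting by $G$ divides $\Delta$ by $4$.

Let $\rho_0,\rho_1,\rho_3$ be the $+$ paths of Lemma \ref{lem:paths}(1), ending at $\varphi_\tA(\ell)$, $\varphi_\tC(\ell)$ and $\varphi_\tD(\ell)$. Let $L$ be the $+$ path from $\ell$ to $\ell'$ followed by the $-$ path back. By Lemma \ref{lem:paths}(3), we may assume $\Delta(L)=1$, after applying complex conjugation if necessary.

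By Lemmas \ref{lem:paths}(2) and \ref{lem:lift}(1), the lifts of $L$ and $L^{-1}$ starting at $\varphi_\tA(\ell)$ are
\[
\varphi_\tA(\ell)\xrightarrow{+}\varphi_\tB(\ell')\xrightarrow{-}\varphi_\tC(\ell)
\qquad\text{and}\qquad
\varphi_\tA(\ell)\xrightarrow{-}\varphi_\tD(\ell')\xrightarrow{+}\varphi_\tD(\ell).
\]
Precede each by $\rho_0$, and close them up with $\rho_1^{-1}$ and $\rho_3^{-1}$ respectively. Since $\omega$ begins with $\tB$, we have $\varphi_\tB(\ell)<\theta<\varphi_\tB(\ell')$. So the two loops have winding numbers $0$ and $-1$. Hence
\begin{equation}\label{eq:delta}
\Delta(\rho_d)=\Delta(\rho_0)+d/4\qquad\text{for }d=0,1,3.
\end{equation}

Let $u$ be the external angle of $\psi(\gamma(\ell))$. The path $\rho_0$ ends at a preimage of its starting point. So $u_*=u+\frac43\Delta(\rho_0)$ satisfies $3u_*\in\Z$. After a rotation by a cube root of unity, we may assume $u_*=0$.

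Write $\delta(x)=d_1d_2\cdots$. Define $\rho(d_1\cdots d_n)$ inductively as $\rho_{d_1}$ followed by the lift of $\rho(d_2\cdots d_n)$ that starts at the end of $\rho_{d_1}$. This is a $+$ path from $\ell$ to some angle $s_n$. We locate its endpoint in two ways.

First, since $\ell<\theta$, the end of $\rho_d$ has the first $k$ symbols belonging to the code letter of the digit $d$. By Lemma \ref{lem:paths}(2) and induction, $s_n$ shares its first $nk$ symbols with $x$ for the threshold $\tau^+$. So every limit of $s_n$ forms a $+$ leaf with $x$. Therefore $\gamma(s_n)\to\gamma(x)$.

Second, the point $\psi(\gamma(s_n))$ has potential a constant times $4^{-n}$. By \eqref{eq:delta}, its external angle is
\[
u+\sum_{j=1}^n4^{1-j}\Delta(\rho_{d_j})=\sum_{j=1}^nd_j4^{-j}+O(4^{-n}).
\]
So it stays at bounded distance from the ray of angle $0.\delta(x)$, in the hyperbolic metric of $\C\setminus\psi(K)$. This ray is periodic, so it lands, and $\psi(\gamma(s_n))$ converges to its landing point.
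\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Let $a_n,d_n\in\Lambda$ be the periodic angles of Proposition \ref{prop:model}(2). They form a $-$ leaf, so $\gamma(a_n)=\gamma(d_n)$. Their digit sequences $U_n^\infty$ and $V_n^\infty$ do not contain $2$. By Proposition \ref{prop:rays}, the rays $\vartheta_n$ and $\vartheta_n'$ of $Q_c$ both land at $\psi(\gamma(a_n))$. This point is repelling, as $Q_c$ has no parabolic cycle.

Thus $c$ is $n$-joined for all $n$, with $z_n(c)=\psi(\gamma(a_n))$. Since $a_n\to\theta$ and $\gamma$ is continuous, $z_n(c)\to\psi(v)=c$. This contradicts Proposition \ref{prop:tower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In any non-empty open set $\mathcal V\subseteq\mathcal N$, the construction of \S\ref{sec:construction} gives a pair of non-renormalizable polynomials with dendrite Julia sets. It is topologically mateable by Theorem \ref{thm:top} and Proposition \ref{prop:epstein}. A conjugacy from the topological mating to a rational map would give a weak mating, which Theorem \ref{thm:weak} excludes.

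Different sequences $(t_n)$ give different angles $\theta$, and only finitely many rays land at $c_-$. So we obtain uncountably many pairs in $\mathcal V$.
\end{proof}

\begin{thebibliography}{BEK12}
\bibitem[AY09]{AY09} M.~Aspenberg and M.~Yampolsky, \emph{Mating non-renormalizable quadratic polynomials}, Comm. Math. Phys. 287 (2009).
\bibitem[BK92]{BK92} C.~Bandt and K.~Keller, \emph{Symbolic dynamics for angle-doubling on the circle I}, Lecture Notes in Math. 1514, Springer, 1992.
\bibitem[BEK12]{BEK12} X.~Buff, A.~Epstein, S.~Koch, D.~Meyer, K.~Pilgrim, M.~Rees and Tan Lei, \emph{Questions about polynomial matings}, Ann. Fac. Sci. Toulouse Math. 21 (2012), 1149--1176.
\bibitem[DH85]{DH85} A.~Douady and J.~Hubbard, \emph{On the dynamics of polynomial-like mappings}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985).
\bibitem[Dud11]{Dud11} D.~Dudko, \emph{Matings with laminations}, arXiv:1112.4780.
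\bibitem[EMS16]{EMS16} D.~Eberlein, S.~Mukherjee and D.~Schleicher, \emph{Rational parameter rays of the Multibrot sets}, in Dynamical Systems, Number Theory and Applications, World Scientific, 2016; arXiv:1410.6729.
\bibitem[FY23]{FY23} Y.~Fu and F.~Yang, \emph{Mating Siegel and parabolic quadratic polynomials}, arXiv:2305.15180.
\bibitem[HT04]{HT04} P.~Ha\"issinsky and Tan Lei, \emph{Convergence of pinching deformations and matings of geometrically finite polynomials}, Fund. Math. 181 (2004).
\bibitem[Hen03]{Hen03} C.~Henriksen, \emph{The combinatorial rigidity conjecture is false for cubic polynomials}, Trans. Amer. Math. Soc. 355 (2003).
\bibitem[Hub93]{Hub93} J.~Hubbard, \emph{Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz}, in Topological Methods in Modern Mathematics, Publish or Perish, 1993.
\bibitem[Jun17]{Jun17} W.~Jung, \emph{Quadratic matings and ray connections}, arXiv:1707.00630.
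\bibitem[Kiw05]{Kiw05} J.~Kiwi, \emph{Combinatorial continuity in complex polynomial dynamics}, Proc. London Math. Soc. 91 (2005).
\bibitem[Lou26]{Lou26} I.~Loukidou, \emph{Infinite chains of perfect fits for expanding Thurston maps}, arXiv:2609.03838.
\bibitem[Luo21]{Luo21} Y.~Luo, \emph{On geometrically finite degenerations II: convergence and divergence}, arXiv:2102.00357.
\bibitem[McM00]{McM00} C.~McMullen, \emph{The Mandelbrot set is universal}, in The Mandelbrot Set, Theme and Variations, Cambridge Univ. Press, 2000.
\bibitem[Mil93]{Mil93} J.~Milnor, \emph{Geometry and dynamics of quadratic rational maps}, Experiment. Math. 2 (1993).
\bibitem[Mil00a]{Mil00a} J.~Milnor, \emph{Local connectivity of Julia sets: expository lectures}, in The Mandelbrot Set, Theme and Variations, Cambridge Univ. Press, 2000.
\bibitem[Mil00b]{Mil00b} J.~Milnor, \emph{Periodic orbits, external rays and the Mandelbrot set}, Ast\'erisque 261 (2000).
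\bibitem[Mj14]{Mj14} M.~Mj, \emph{Cannon--Thurston maps for surface groups}, Ann. of Math. 179 (2014); \emph{Ending laminations and Cannon--Thurston maps}, Geom. Funct. Anal. 24 (2014).
\bibitem[PM12]{PM12} C.~Petersen and D.~Meyer, \emph{On the notions of mating}, Ann. Fac. Sci. Toulouse Math. 21 (2012), 839--876.
\bibitem[Prz86]{Prz86} F.~Przytycki, \emph{Riemann map and holomorphic dynamics}, Invent. Math. 85 (1986).
\bibitem[Ree92]{Ree92} M.~Rees, \emph{A partial description of parameter space of rational maps of degree two I}, Acta Math. 168 (1992).
\bibitem[Sch04]{Sch04} D.~Schleicher, \emph{On fibers and local connectivity of Mandelbrot and Multibrot sets}, Proc. Sympos. Pure Math. 72 (2004); arXiv:math/9902155.
\bibitem[Shi00]{Shi00} M.~Shishikura, \emph{On a theorem of M. Rees for matings of polynomials}, in The Mandelbrot Set, Theme and Variations, Cambridge Univ. Press, 2000.
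\bibitem[ST00]{ST00} M.~Shishikura and Tan Lei, \emph{A family of cubic rational maps and matings of cubic polynomials}, Experiment. Math. 9 (2000).
\bibitem[S\o r00]{Sor00} D.~S\o rensen, \emph{Infinitely renormalizable quadratic polynomials, with non-locally connected Julia set}, J. Geom. Anal. 10 (2000).
\bibitem[Tan92]{Tan92} Tan Lei, \emph{Matings of quadratic polynomials}, Ergodic Theory Dynam. Systems 12 (1992).
\bibitem[Thu09]{Thu09} W.~Thurston, \emph{On the geometry and dynamics of iterated rational maps}, in Complex Dynamics: Families and Friends, A K Peters, 2009.
\bibitem[Ven26]{Ven26} E.~Ventilari Sodr\'e, \emph{Quadratic Hubbard trees, automata, and ray connections}, arXiv:2611.04190.
\bibitem[YZ01]{YZ01} M.~Yampolsky and S.~Zakeri, \emph{Mating Siegel quadratic polynomials}, J. Amer. Math. Soc. 14 (2001).
\bibitem[You48]{You48} J.~W.~T.~Youngs, \emph{Homeomorphic approximations to monotone mappings}, Duke Math. J. 15 (1948).
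\end{thebibliography}

\end{document}
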